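\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\A{{\mathbb{A}}}
\def\C{{\mathbb{C}}}
\def\K{{\mathbb{K}}}
\def\P{{\mathbb{P}}}
\def\Q{{\mathbb{Q}}}
\def\Z{{\mathbb{Z}}}
\def\O{{\mathcal{O}}}
\def\X{{\mathcal{X}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{Explicit bounds for irreducible components of stable limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a stable limit of smooth complex projective $n$-folds with ample canonical class has at most $(2n+4)^{2n^2+7n}K^n$ irreducible components. The growth in $K^n$ is optimal, and the constant must be at least exponential in $n$. Without smoothability it would have to be doubly exponential. This answers Koll\'ar's effectivity problem for the number of components of these limits, in every dimension.
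\end{abstract}

\maketitle

\section{Introduction} \label{intro}

The moduli space of smooth projective varieties with ample canonical class is compactified by stable varieties, which have semi log canonical singularities and ample canonical class. The construction goes back to Koll\'ar and Shepherd-Barron \cite{KSB88}. Stable varieties of given dimension $n$ and volume $K^n$ form a bounded family, by Alexeev \cite{A94} for $n=2$ and by Hacon, McKernan and Xu \cite{HMX18} in general. Koll\'ar's effectivity problem \cite[Problem 1.24.3]{K17} asks for explicit control of the varieties which appear in the boundary. Their most basic invariant is the number of irreducible components, which for curves of genus $g$ is at most $2g-2$.

Much of the progress on this problem concerns normal surfaces. Improving on Y.~Lee \cite{L99}, Rana and Urz\'ua \cite{RU17} bounded the length of the singularity of a nonrational stable surface with one T-singularity by an explicit linear function of $K^2$; see also \cite{ES17}, \cite{FRU23}. Our goal is a bound of the same kind, explicit and linear in the volume, for the number of components in any dimension.

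Consider a family of smooth complex projective $n$-folds of general type over a punctured curve $B\setminus\{0\}$, with generic fibre $X$. After a finite base change, the family of canonical models extends uniquely to $\X\to B$ so that the fibre $W$ over $0$ is reduced, $(\X,W)$ is log canonical, and $K_\X+W$ is ample over $B$ \cite{KSB88}, \cite{HX13}. We call $W$ the \textit{stable limit}, and we write $N(W)$ for its number of irreducible components.

The known way to bound $N(W)$ is to bound the volume of each component from below. By \cite[Theorem 1.3]{HMX14}, that volume is at least some $\epsilon_n>0$, and so $$N(W)\leq K_W^n/\epsilon_n.$$ An explicit $\epsilon_2$ is given in \cite{AM04}, but the proof for general $n$ gives no value. Moreover, $\epsilon_n$ is necessarily doubly exponentially small in $n$, and components as small as that do occur in limits of smooth hypersurfaces (Remark \ref{tiny}). We prove that they are never numerous.

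\begin{theorem} \label{main}
Let $W$ be a stable limit of smooth projective $n$-folds with ample canonical class. Then $$N(W)\leq (2n+4)^{2n^2+7n}\,K_W^n.$$
\end{theorem}

The proof uses no boundedness theorem and no lower bound for the volumes of the components. It starts from a description of where the components are.

\begin{theorem} \label{locate}
Let $f\colon X\to\P^1$ be a surjective morphism defined over $\C(B)$, and assume, after a base change, that its critical values are defined over $\C(B)$. For every irreducible component $W_i$ of $W$ there are two critical values $a\neq b$ in $\A^1$ such that $(f-a)/(b-a)$ restricts to a nonconstant rational function on $W_i$.
\end{theorem}

Viehweg and Zuo proved that a morphism onto $\P^1$ from a projective manifold of nonnegative Kodaira dimension has at least three singular fibres \cite{VZ01}. Theorem \ref{locate} is a non-archimedean version of their result, the three points being $a$, $b$ and $\infty$. For hyperelliptic curves it is the familiar fact that components come from clusters of branch points; see \cite{DDMM23}. Applying it to $n$ successive pencils, we obtain a finite list of valuations, read off from the roots of discriminants, which contains all components of $W$ (Proposition \ref{tower}).

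That list is too long to give a linear bound. We shorten it by choosing projective coordinates in which the components are evenly spread. The outcome involves the polar degrees $\delta_1,\ldots,\delta_{n+1}$ of an embedding, which are recalled in Section \ref{bounding}.

\begin{theorem} \label{polar}
Assume that $X\subset\P^r$ is smooth, of general type, and not contained in a hyperplane. Let $\delta$ be its largest polar degree. Then $$N(W)\leq 4\delta\Big(\frac{n(n+3)\,\delta}{r+1}\Big)^n.$$
\end{theorem}

For a suitable pluricanonical embedding the ratio $\delta/(r+1)$ is bounded in terms of $n$, and Theorem \ref{main} follows.

Several ideas in the proof come from elsewhere. Weights of pluricanonical forms are from \cite{KS06}, \cite{MN15}, \cite{T16}, and our estimates of their mass are of the type studied in \cite{BJ17}. The observation that the extra singular fibres of a cyclic cover can be ignored is the main tool of \cite{VZ01}. The choice of coordinates adapts semistable reduction for configurations of points, as in \cite{M77}, and the way we use it was suggested by polynomial partitioning \cite{GK15}.

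Theorem \ref{locate} is proved in Section \ref{locating}, and Theorems \ref{main} and \ref{polar} in Section \ref{bounding}. Section \ref{examples} deals with optimality. In Subsection \ref{linear} we note that linear growth in $K_W^n$ is attained in every dimension. In Subsection \ref{exponential} we construct, for odd $n$, a limit of smooth hypersurfaces with $K_W^n=n+3$ and $N(W)\geq 2^{(n+1)/2}$. In Subsection \ref{nonsmoothable} we give stable varieties for which $N(W)/K_W^n$ is doubly exponential in $n$. We do not determine the best constant in Theorem \ref{main}, and we do not bound the Cartier index of $W$, which is another part of Koll\'ar's problem.

\section{Locating} \label{locating}

Let $\K$ be an algebraic closure of $\C(t)$, with a fixed extension $\ord$ of the $t$-adic valuation. Its value group is $\Q$ and its residue field is $\C$. The \textit{Gauss valuation} in $x_1,\ldots,x_j$ is the unique extension of $\ord$ to $\K(x_1,\ldots,x_j)$ for which the $x_i$ are units with algebraically independent residues.

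Let $X$ be a smooth projective variety over $\K$ of dimension $n\geq1$. An extension $w$ of $\ord$ to $\K(X)$ is \textit{divisorial} if its residue field has transcendence degree $n$ over $\C$. Equivalently, $w$ is one of the finitely many extensions of the Gauss valuation in some $x_1,\ldots,x_n\in\K(X)$. The \textit{weight} at $w$ of a nonzero rational $m$-canonical form $s=\varphi\,(\dlog x_1\wedge\cdots\wedge\dlog x_n)^m$ is $$\wt_s(w)=w(\varphi)/m.$$

We recall what this means geometrically. A finite extension of $\C(t)$ inside $\K$ is the function field of a pointed curve $(0\in B)$; let $\tau$ be a uniformizer at $0$. Assume that $X$, $s$ and the $x_i$ are defined over $\C(B)$. Then $w$ restricts to $c\cdot\ord_E$, where $c>0$ and $E$ is a component of the central fibre of some normal model $\X\to B$. Every such component comes from some $w$. The form $\dlog x_1\wedge\cdots\wedge\dlog x_n\wedge\dlog\tau$ generates $K_\X+E$ at the generic point of $E$. Hence
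\begin{equation} \label{weight}
\wt_s(w)=\frac{c}{m}\,\ord_E(\tilde s),\qquad \tilde s=s\wedge(\dlog\tau)^m,
\end{equation}
where $\tilde s$ is regarded as a rational section of $m(K_\X+E)$. In particular, the weight does not depend on the $x_i$.

\begin{definition}
A divisorial valuation $w$ is a \textbf{peak} of $X$ if there is a nonzero $s\in H^0(X,mK_X)$, for some $m>0$, such that $\wt_s$ attains its minimum at $w$, and attains it at only finitely many divisorial valuations.
\end{definition}

Peaks depend only on the birational class of $X$.

\begin{lemma} \label{components}
Assume that $X$ is of general type, with stable limit $W$.
\begin{itemize}
\item[1.] Each irreducible component of $W$ comes from a peak of $X$.
\item[2.] Let $s_0,\ldots,s_l\in H^0(X,mK_X)$ have weight $\geq 0$ at all divisorial valuations, and weight $0$ at $w$. If the residues of the $s_i/s_0$ at $w$ generate a field of transcendence degree $n$, then $w$ defines a component of $W$.
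\end{itemize}
\end{lemma}

\begin{proof}
Let $\X\to B$ be the stable model. If $m(K_\X+W)$ is Cartier and $\tilde s$ is a section of it with zero divisor $D$, then (\ref{weight}) gives $$\wt_s(w)=A(w)+w(D)/m,$$ where $A(w)\geq0$ is the log discrepancy of $w$ with respect to $(\X,W)$.

For (1), fix a component $W_i$. By ampleness, after shrinking $B$, there is an $\tilde s$ which vanishes on the other components and on the singular locus of $W$, but not on $W_i$. Then $\wt_s\geq0$, with equality along $W_i$. If $\wt_s(w)=0$, then $A(w)=0$ and the centre of $w$ contains a smooth point of $W$ lying on $W_i$. So $w$ restricts to a multiple of $\ord_{W_i}$. There are finitely many such $w$, since they all extend the same Gauss valuation.

For (2), after a base change and taking powers, the $\tilde s_i$ are sections of a line bundle $m(K_\X+W)$ near $W$. None of them vanishes at the generic point of the centre of $w$. Thus the $s_i/s_0$ are regular there, and the centre has dimension $n$.
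\end{proof}

The advantage of peaks is that they pass to generic fibres.

\begin{lemma} \label{fibres}
Let $\K\subset F\subset\K(X)$ be a field of transcendence degree $j<n$ which is algebraically closed in $\K(X)$. Let $X'$ be a smooth projective variety over $\bar F$ with function field $\bar F\otimes_F\K(X)$. Let $w$ be a peak of $X$, and fix any extension of $w|_F$ to $\bar F$. Then $\bar F$ is isomorphic to $\K$ as a valued field, and $w$ extends to a peak of $X'$.
\end{lemma}

\begin{proof}
In an extension of valued fields, the residual transcendence degree is at most the transcendence degree. Hence there are units $z_1,\ldots,z_j\in F$ with algebraically independent residues. The valuation is trivial on the algebraic closure $C$ of $\C(z_1,\ldots,z_j)$, and $\bar F$ is an algebraic closure of $C(t)$. The first claim follows, because $C\cong\C$ as abstract fields and all extensions of the $t$-adic valuation are conjugate.

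Let $s$ be a form showing that $w$ is a peak. Then $$s'=s/(\dlog z_1\wedge\cdots\wedge\dlog z_j)^m$$ is a regular $m$-canonical form on the generic fibre of a morphism of smooth projective models of $\K(X)$ and $F$, and therefore on $X'$. A divisorial valuation $u'$ of $X'$ restricts to a divisorial valuation $u$ of $X$. Choose units $x_{j+1},\ldots,x_n\in\K(X)$ whose residues at $u$ complete those of the $z_i$ to a transcendence basis. Then $u'$ extends the Gauss valuation of $\bar F(x_{j+1},\ldots,x_n)$. It follows that $\wt_{s'}(u')=\wt_s(u)$, and that $u'\mapsto u$ has finite fibres. Finally, extend $w$ to $\bar F\otimes_F\K(X)$, and conjugate by $\mathrm{Gal}(\bar F/F)$ so that it induces the chosen valuation on $\bar F$. This extension minimizes $\wt_{s'}$, and so it is a peak.
\end{proof}

We now prove an approximate maximum principle over $\C$. On $\C^*$ we use the coordinate $\zeta=\log z$, its area form $dA$, and the annuli $A_R=\{|\mathrm{Re}\,\zeta|\leq R\}$.

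\begin{proposition} \label{maximum}
Let $U\subset\C^*$ be Zariski open, let $g\colon Y\to U$ be a smooth projective morphism of relative dimension $d$ with $Y$ irreducible, and let $0\neq s\in H^0(Y,mK_{Y/U})$. Put $$\mu(z)=\int_{Y_z}|s|^{2/m}.$$ Let $\pi\colon Z\to Y$ be a projective, generically finite and surjective morphism from a smooth variety, such that $\pi^*s=\sigma^m$ with $\sigma\in H^0(Z,\pi^*K_{Y/U})$. Assume that $h=g\circ\pi$ is smooth outside a finite set $\Sigma'\subset U$.

Let $R>2$ be such that $A_{R+2}\subset U$ and $\Sigma'\cap A_{R+2}\subset A_{R-2}$. Then $$\sup_{A_R}\mu\leq c\,R^{2d}\int_{A_{R+1}\setminus A_{R-1}}\mu\,dA,$$ where $c$ depends only on $d$ and on the $d$-th Betti number of the smooth fibres of $h$.
\end{proposition}

\begin{proof}
Fix a K\"ahler form on $Z$ coming from a projective embedding. Over $U\setminus\Sigma'$ consider $E=\bigoplus_q R^qh_*\Omega^{d-q}_{Z/U}$, with the $L^2$ norm of harmonic representatives. Through the Lefschetz decomposition, this is the Hodge metric on an orthogonal sum of polarized variations of Hodge structure. Let $\theta\colon E\to E$ be the Kodaira--Spencer map in the direction $\partial/\partial\zeta$, so that $\theta^{d+1}=0$. We use two standard facts.

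\textbf{(a)} The curvature $\Theta$ of $E$ satisfies $\langle\Theta\beta,\beta\rangle=|\theta\beta|^2-|\theta^*\beta|^2$ \cite[Section 7]{S73}. Hence a nonzero holomorphic section $\beta$ of a sum of copies of $E$ satisfies $$\partial_\zeta\partial_{\bar\zeta}\log|\beta|^2\geq-|\theta\beta|^2/|\beta|^2.$$

\textbf{(b)} For a polarized variation of Hodge structure on the unit disc, the norm of $\theta$ at the origin is bounded in terms of the Hodge numbers \cite[Corollary 3.17]{S73}. Hence $|\theta|\leq c_1$ on $A_{R+1}\setminus A_{R-1}$, where $c_1$ depends only on $d$ and the rank of $E$.

The section $\sigma$ gives a section $\alpha$ of $h_*\Omega^d_{Z/U}\subset E$, and $|\alpha|^2$ is a constant multiple of $\mu$. We claim that each $|\theta^k\alpha|$ is bounded near $\Sigma'$. As in \cite[Section 3]{VZ01}, we tensor the exact sequences $$0\to g^*\Omega^1_U\otimes\Omega^{p-1}_{Y/U}\to\Omega^p_Y\to\Omega^p_{Y/U}\to0$$ with $K_{Y/U}^{-1}$. This gives connecting maps $\psi\colon G^q\to G^{q+1}$ on the whole of $U$, where $G^q=R^qg_*(\Omega^{d-q}_{Y/U}\otimes K_{Y/U}^{-1})$. Pulling back by $\pi$ and multiplying by $\sigma$ maps these sequences to the corresponding sequences for $h$, whose connecting maps are $\theta$. So $\theta^k\alpha$ is the image of $\psi^k(1)$, where $1\in G^0=g_*\O_Y$.

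Over a disc around a point of $\Sigma'$, represent $\psi^k(1)$ by a Dolbeault form. Lift it to a $C^\infty$ form with values in $\Omega^{d-k}_Y\otimes K_{Y/U}^{-1}$, pull it back, and multiply by $\sigma$. We obtain a $C^\infty$ form on the full preimage of the disc in $Z$, and its restrictions to the smooth fibres represent $\theta^k\alpha$. Over a smaller disc these restrictions are pointwise bounded. The fibres have constant volume, and harmonic forms minimize the $L^2$ norm in a Dolbeault class. This proves the claim.

Now take $\beta=(\alpha,R\theta\alpha,\ldots,R^d\theta^d\alpha)$. Then $|\theta\beta|\leq|\beta|/R$, and so by (a) the function $$\log|\beta|^2+2(\mathrm{Re}\,\zeta)^2/R^2$$ is subharmonic on $U\setminus\Sigma'$. By the claim, it extends to a subharmonic function on $U$. The maximum principle and (b) give $$\sup_{A_R}|\alpha|^2\leq e^2\sup_{\partial A_R}|\beta|^2\leq e^2\Big(\sum_{k=0}^d(c_1R)^{2k}\Big)\sup_{\partial A_R}|\alpha|^2.$$ For $\zeta_0\in\partial A_R$, the function $|\alpha|^2\exp(c_1^2|\zeta-\zeta_0|^2)$ is subharmonic on $|\zeta-\zeta_0|<1$, again by (a) and (b). The mean value inequality on this disc finishes the proof.
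\end{proof}

The next result, together with Lemma \ref{components}, gives Theorem \ref{locate}.

\begin{theorem} \label{three}
Let $f\colon X\to\P^1$ be a surjective morphism which is smooth over $\A^1\setminus\Sigma$, where $\Sigma\subset\K$ is finite. Let $w$ be a peak of $X$. Then there are $a\neq b$ in $\Sigma$ such that $w|_{\K(f)}$ is the Gauss valuation in $(f-a)/(b-a)$.
\end{theorem}

\begin{proof}
The restriction $w|_{\K(f)}$ has a transcendental residue field extension. Since $\K$ is algebraically closed, it is the Gauss valuation in some affine coordinate $z$ of $\A^1$, which we use from now on. If two points of $\Sigma$ are integral and have different residues, we are done. Otherwise, after adding a complex number to $z$, we have $\ord(a)\neq0$ for all $a\in\Sigma$. We will derive a contradiction.

Let $s$ be a form showing that $w$ is a peak, scaled so that $\min\wt_s=0$. Let $Z\to X$ be a resolution of a component of the cyclic cover defined by $s$. Let $\Sigma'\subset\K$ be a finite set outside of which $Z$ is smooth over $\A^1$. Choose $(0\in B)$ such that all these data are defined over $\C(B)$. Changing notation and rescaling the valuations, we may assume that $t$ is a local coordinate at $0$ and $\ord(t)=1$.

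Take $\varepsilon>0$ smaller than all nonzero numbers $|\ord(a)|$ with $a\in\Sigma\cup\Sigma'$, and smaller than all nonzero numbers $|u(z)|$ with $\wt_s(u)=0$. For small complex $t\neq0$ put $R=\varepsilon\log(1/|t|)$. Then Proposition \ref{maximum} applies to $z\colon X_t\to\P^1$ over $U=\C^*\setminus\Sigma(t)$ and to the form $s/(\dlog z)^m$, with $d=n-1$ and with $c$ independent of $t$. Up to a constant factor, $\mu\,dA$ is the direct image of the measure $|s|^{2/m}$ on $X_t$. We now estimate both sides of the inequality.

Choose a smooth projective model $\X\to B$, birational to the given one, on which $w$ is a divisor, and on which the divisors of $t$, $z$ and $\tilde s$ lie in a simple normal crossings divisor. Cover the central fibre by finitely many small polydiscs with coordinates $|y_i|<1$ such that $$t=\prod_{i=0}^n y_i^{b_i},\quad |z|\asymp\prod_{i=0}^n|y_i|^{e_i},\quad \tilde s=(\text{unit})\prod_{i=0}^n y_i^{ma_i}\,(\dlog y_0\wedge\cdots\wedge\dlog y_n)^m.$$ If $b_i=0$, then $a_i\geq1$ because $s$ is regular. If $b_i>0$, then $a_i\geq0$ by (\ref{weight}). At most one $a_i$ is zero: otherwise, repeated blow-ups of the intersection of two such divisors would produce infinitely many valuations of weight $0$. So we may number the coordinates so that $b_0>0$ and $a_i>0$ for all $i\geq1$. In this chart the projection of $X_t$ to $(y_1,\ldots,y_n)$ is at most $b_0$-to-one, and $$|s|^{2/m}\asymp|y_0|^{2a_0}\prod_{i\geq1}|y_i|^{2a_i-2}\,dV(y_1,\ldots,y_n).$$

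If $a_0>0$, then this density is at most $|t|^\eta\prod_{i\geq1}|y_i|^{a_i-2}$ for small $\eta>0$. So the whole chart has mass $O(|t|^\eta)$.

If $a_0=0$, then $y_0=0$ has weight $0$, and so $\gamma=e_0/b_0$ is different from $\pm\varepsilon$. Over $A_{R+1}\setminus A_{R-1}$ we have $$\prod_{i\geq1}|y_i|^{e_i-\gamma b_i}\asymp|z|\,|t|^{-\gamma}\asymp|t|^{\pm\varepsilon-\gamma}.$$ Hence some $|y_i|$ with $i\geq1$ is at most a fixed positive power of $|t|$. This region also has mass $O(|t|^\eta)$ for some $\eta>0$.

Therefore $\sup_{A_R}\mu=O(R^{2d}|t|^\eta)$, which tends to $0$. On the other hand, consider a chart at a general point of the divisor of $w$. There $a_0=0$ and $z$ is a unit. Its mass is bounded below by a positive constant, and it lies over a fixed annulus. So $\sup_{A_R}\mu$ is bounded away from $0$, a contradiction.
\end{proof}

\begin{remark} \label{discs}
The Gauss valuation in $(f-a)/(b-a)$ depends only on the smallest closed disc containing $a$ and $b$. Two discs are nested or disjoint. Hence the pairs in a set of $l\geq1$ points give at most $l-1$ valuations.
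\end{remark}

\section{Bounding} \label{bounding}

Let $X\subset\P^r$ be a smooth $n$-fold over $\K$ which is not contained in a hyperplane, with $r>n$. Let $L=\O_X(1)$, and let $V$ be the space of linear forms.

For $1\leq k\leq n+1$, let $\Gamma_k\subset V^k$ be the set of $(u_1,\ldots,u_k)$ which have a common zero on $X$ at which their differentials on $X$ are dependent. It is a proper closed subset, invariant under $\mathrm{GL}_k$. Let $H_k$ be a reduced equation of the union of its components of codimension one, with $H_k=1$ if there are none. Then $$H_k(gu)=\det(g)^{\delta_k}H_k(u)\qquad(g\in\mathrm{GL}_k)$$ for an integer $\delta_k\geq0$. Thus $H_k$ has degree $\delta_k$ in each $u_i$. The $H_k$ are the associated forms of \cite{GKZ94}, and the $\delta_k$ are the \textit{polar degrees}; see \cite{Ko16}. In particular, $H_{n+1}$ is the Chow form and $\delta_{n+1}=L^n$.

\begin{lemma} \label{degrees}
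We have $\delta_k\leq(K_X+(n+1)L)^{n+1-k}\cdot L^{k-1}$.
\end{lemma}

\begin{proof}
We may assume $k\leq n$. Let $Y\subset X$ be cut out by $k-1$ general linear forms, and let $d=n+1-k$ be its dimension. Then $\delta_k$ is the number of singular members in a general pencil of hyperplane sections of $Y$. The bundle $J$ of $1$-jets of $L|_Y$ has rank $d+1$ and is generated by $V$. The singular members give distinct points at which two general sections of $J$ are dependent. So $\delta_k\leq c_d(J)\leq c_1(J)^d$, where the second inequality follows from the nonnegativity of Schur classes of a globally generated bundle \cite[Example 12.1.7]{F98}. Finally, $c_1(J)=K_Y+(d+1)L|_Y=(K_X+(n+1)L)|_Y$.
\end{proof}

\begin{notation}
Given general $\ell_0,\ldots,\ell_{n+1}\in V$, we write $f_i=\ell_i/\ell_0$ and $F_k=\K(f_1,\ldots,f_k)\subset\K(X)$, so that $F_0=\K$ and $F_{n+1}=\K(X)$. We also write $$\Delta_k(T_1,\ldots,T_k)=H_k(\ell_1-T_1\ell_0,\ldots,\ell_k-T_k\ell_0).$$ The polynomial $D_k(T)=\Delta_k(f_1,\ldots,f_{k-1},T)\in F_{k-1}[T]$ is nonzero, of degree at most $\delta_k$.
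\end{notation}

\begin{proposition} \label{tower}
For general $\ell_0,\ldots,\ell_{n+1}$ the following holds. Let $w$ be any peak of $X$, let $1\leq k\leq n+1$, and fix an extension of $w|_{F_{k-1}}$ to $\bar F_{k-1}$.
\begin{itemize}
\item[1.] If $k\leq n$, then $w|_{F_k}$ is the restriction of the Gauss valuation in $(f_k-a)/(b-a)$, for two roots $a\neq b$ of $D_k$.
\item[2.] If $k=n+1$, then $w$ is induced by an $F_n$-embedding $\K(X)\to\bar F_n$ which sends $f_{n+1}$ to a root of $D_{n+1}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $k\leq n$. Regarding $f_1,\ldots,f_{k-1}$ as scalars, let $X'$ be the linear section $\{\ell_i=f_i\ell_0,\ 1\leq i<k\}$ of $X$ over $\bar F_{k-1}$. By Bertini's theorem it is smooth and irreducible, and its function field is $\bar F_{k-1}\otimes_{F_{k-1}}\K(X)$. We blow up the transversal intersection $X'\cap\{\ell_0=\ell_k=0\}$. Then $f_k$ becomes a morphism to $\P^1$, whose fibre over $T$ is $X'\cap\{\ell_k=T\ell_0\}$.

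This fibre is singular only if $(\ell_1-f_1\ell_0,\ldots,\ell_{k-1}-f_{k-1}\ell_0,\ell_k-T\ell_0)$ lies in $\Gamma_k$. As the $\ell_i$ are general, the components of $\Gamma_k$ of codimension at least two have preimage of codimension at least two in the space of $(T_1,\ldots,T_k)$. That preimage does not dominate the space of $(T_1,\ldots,T_{k-1})$. Hence all finite critical values are roots of $D_k$, and (1) follows from Lemma \ref{fibres} and Theorem \ref{three}.

For (2), note that $D_{n+1}(f_{n+1})=0$. Every extension of a valuation to a finite field extension is induced by an embedding into the valued algebraic closure.
\end{proof}

This already bounds the number of peaks by $\delta_1\cdots\delta_{n+1}$. To get a linear bound, we will replace all factors but one by small local multiplicities.

A basis $e=(e_0,\ldots,e_r)$ of $V$ identifies $\P^r$ with the generic fibre of a projective space over the valuation ring of $\K$. A divisorial valuation $w$ then has a \textit{centre} $C\subset\P^r_\C$, which is an irreducible closed subvariety of dimension at most $n$. Fix $0\neq u_0\in V$, and write $w(u)=w(u/u_0)$ for $u\in V$ and $w(e)=\min_jw(e_j)$. A complex linear combination $u$ of the $e_j$ vanishes on $C$ exactly when $w(u)>w(e)$.

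\begin{lemma} \label{balance}
Let $w_1,\ldots,w_N$ be divisorial valuations of $X$. There is a basis of $V$ such that their centres $C_1,\ldots,C_N$ satisfy $$\#\{i: C_i\subset\Pi\}\leq\frac{\dim\Pi+1}{r+1}\,N$$ for every linear subspace $\Pi\subset\P^r_\C$.
\end{lemma}

\begin{proof}
Choose $(0\in B)$ such that $X\subset\P^r$ and $u_0$ are defined over $\C(B)$, and such that each $w_i$ comes from a component of multiplicity one of the central fibre of a model of $X$. This is possible by Abhyankar's lemma. As before, we may assume that $t$ is a uniformizer and $\ord(t)=1$. We only consider forms defined over $\C(B)$, so the $w_i$ take integer values on them. For a basis $e$, put $$\Phi(e)=\sum_{i=1}^Nw_i(e)-\frac{N}{r+1}\ord(\det e),$$ where the determinant is taken with respect to a fixed basis.

We check that $\Phi$ is bounded above. Fix $i$, and let $E^\circ$ be a dense open subset of the divisor of $w_i$ along which the model is smooth over $B$, and which avoids the closure of $\{u_0=0\}\subset X$. The points of $X(\K)$ specializing into $E^\circ$ are Zariski dense, so there are linearly independent points $p_0,\ldots,p_r$ among them. For $u\neq0$ the function $t^{-w_i(u)}u/u_0$ is regular along $E^\circ$. Hence $\ord\,(u/u_0)(p_l)\geq w_i(u)$. Taking the determinant of the matrix $\big((e_j/u_0)(p_l)\big)$, we get $(r+1)w_i(e)\leq\ord(\det e)+\text{const}$, as required.

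Since $\Phi$ takes values in $\frac{1}{r+1}\Z$, it attains its maximum at some $e$. Let $\Pi$ have dimension $\lambda$. After a complex linear change of basis, which does not alter $\Phi$, we have $\Pi=\{e_{\lambda+1}=\cdots=e_r=0\}$. Let $e'=(te_0,\ldots,te_\lambda,e_{\lambda+1},\ldots,e_r)$. Then $w_i(e')\geq w_i(e)$ for all $i$, and $w_i(e')\geq w_i(e)+1$ when $C_i\subset\Pi$. The inequality $\Phi(e')\leq\Phi(e)$ gives the result.
\end{proof}

Fix a basis of $V$, and let $V_\C$ be its complex span. Scale $H_k$ so that its coefficients are integral and its reduction $\bar H_k$ is nonzero. For $\ell_i\in V_\C$, let $\bar\Delta_k$ be the reduction of $\Delta_k$. For $x\in\P^r(\C)$, define $\nu_k(x)$ as the order of vanishing of $\bar H_k$ along the linear subspace $\{u_1(x)=\cdots=u_k(x)=0\}$ of $V_\C^k$.

\begin{lemma} \label{mult}
The numbers $\nu_k(x)$ have the following properties.
\begin{itemize}
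\item[1.] If $x_1,\ldots,x_l$ are linearly independent, then $\sum_j\nu_k(x_j)\leq k\delta_k$.
\item[2.] Given $x$, for general $\ell_i\in V_\C$ the polynomial $\bar\Delta_k(f_1(x),\ldots,f_{k-1}(x),T)$ vanishes to order exactly $\nu_k(x)$ at $T=f_k(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (1), take coordinates in which the $x_j$ are coordinate points. Then $\bar H_k$ is a form of degree $k\delta_k$ in the entries of a $k\times(r+1)$ matrix. Each of its monomials has degree at least $\nu_k(x_j)$ in the column of $x_j$.

For (2), fix $\ell_0$ with $\ell_0(x)\neq0$. For forms $u_i$ vanishing at $x$ and $c\in\C^k$, write $$\bar H_k(u_1+c_1\ell_0,\ldots,u_k+c_k\ell_0)=G(u,c)+(\text{higher order in }c),$$ where $G\neq0$ is homogeneous of degree $\nu_k(x)$ in $c$. The polynomial $G$ is semi-invariant under the simultaneous action of $\mathrm{GL}_k$ on $u$ and $c$, which is transitive on nonzero $c$. So $G(u,(0,\ldots,0,1))\neq0$ for general $u$. Now take $u_i=\ell_i-f_i(x)\ell_0$ and $c=(0,\ldots,0,f_k(x)-T)$.
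\end{proof}

By Lemma \ref{components}, the next result contains Theorem \ref{polar}.

\begin{theorem} \label{count}
Let $\delta=\max_k\delta_k$ and $M=n(n+3)\delta/(r+1)$. Then $X$ has at most $4\delta M^n$ peaks.
\end{theorem}

\begin{proof}
We have $\delta\geq L^n\geq r-n+1\geq(r+1)/(n+1)$, and so $M\geq2$. Let $w_1,\ldots,w_N$ be distinct peaks, and choose a basis as in Lemma \ref{balance}. We say that $w_i$ is \textit{light} if for each $2\leq k\leq n+1$ there is a point $x_{i,k}\in C_i$ with $\nu_k(x_{i,k})\leq M$.

We first show that at least half of the $w_i$ are light. Let $\Pi_k$ be the span of the points with $\nu_k>M$. By Lemma \ref{mult}(1), we have $\dim\Pi_k+1\leq k\delta/M$. If $w_i$ is not light, then $C_i$ lies in some $\Pi_k$. By Lemma \ref{balance}, the number of such $i$ is at most $$\sum_{k=2}^{n+1}\frac{k\delta}{M(r+1)}\,N=\frac N2.$$

Next we choose $\ell_0,\ldots,\ell_{n+1}$ general in $V_\C$. Since $V_\C$ is Zariski dense in $V$, Proposition \ref{tower} applies. We may also assume that $\ell_0(x_{i,k})\neq0$ and that Lemma \ref{mult}(2) holds at each $x_{i,k}$. By the usual properties of general projections, we may assume in addition that for each centre $C$ of dimension $j$:
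\begin{itemize}
\item[(i)] $\ell_0$ does not vanish identically on $C$, and $f_1,\ldots,f_j$ are algebraically independent on $C$;
\item[(ii)] $(f_1,\ldots,f_{j+1})$ maps $C$ birationally to a hypersurface in $\A^{j+1}$, and different centres of dimension $j$ give different hypersurfaces.
\end{itemize}

Fix $0\leq j\leq n$. We count the light peaks $w$ whose centre $C$ has dimension $j$, by determining $w|_{F_k}$ for $k=j,\ldots,n+1$ in turn. By (i), each $f_i$ is integral at $w$ with residue $f_i|_C$, and $w|_{F_j}$ is the Gauss valuation in $f_1,\ldots,f_j$. By Proposition \ref{tower} and Remark \ref{discs}, there are at most $\delta$ possibilities for $w|_{F_{j+1}}$. Each of them determines the algebraic relations among the residues of $f_1,\ldots,f_{j+1}$. So by (ii) it determines $C$.

Now let $k\geq j+2$, assume that $w|_{F_{k-1}}$ is given, and fix an extension of it to $\bar F_{k-1}$. By (ii), the function $f_k|_C$ is a quotient of complex polynomials in $f_1|_C,\ldots,f_{j+1}|_C$. The same quotient defines an element $\varphi\in F_{j+1}$, depending only on $C$, such that $$w(f_k-\varphi)>0.$$ The Gauss valuation in $(f_k-a)/(b-a)$ gives $f_k-\varphi$ the smaller of the values of $a-\varphi$ and $b-a$. Hence the roots $a,b$ in Proposition \ref{tower}(1) are integral and have the same residue $\bar\varphi=f_k|_C$ as $\varphi$. The same holds for the root in Proposition \ref{tower}(2).

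The polynomial $D_k$ has integral coefficients, and its reduction is $$\bar\Delta_k(f_1|_C,\ldots,f_{k-1}|_C,T).$$ By Lemma \ref{mult}(2) and semicontinuity along $C$, this is nonzero and vanishes to order at most $M$ at $T=\bar\varphi$. By Gauss's lemma, at most $M$ roots of $D_k$ have residue $\bar\varphi$. Using Remark \ref{discs} again, there are at most $M$ possibilities for $w|_{F_k}$.

So at most $\delta M^{n-j}$ light peaks have a centre of dimension $j$. Therefore $$\frac N2\leq\sum_{j=0}^n\delta M^{n-j}\leq2\delta M^n,$$ which is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $v=K_X^n=K_W^n$. By Angehrn and Siu \cite{AS95}, the divisor $K_X+aA$ is free for every ample $A$ and every $a\geq(n^2+n+2)/2$. If $A$ is ample and free and $A'$ is nef, then $K_X+(n+2)A+A'$ is very ample \cite[Example 1.8.23]{La04}. Hence $mK_X$ is very ample for all $m\geq m_0=(n+2)^3$. We embed $X$ by the complete linear system of $L=mK_X$, where $m=(n+1)m_0$.

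By Kodaira vanishing, $P(l)=h^0(lK_X)$ agrees for $l\geq2$ with a polynomial whose leading term is $vl^n/n!$. Taking its $n$-th difference, we get $$m_0^nv=\sum_{i=0}^n(-1)^{n-i}\binom ni P\big((i+1)m_0\big)\leq2^nP(m).$$ So $r+1=P(m)\geq m^nv/(2n+2)^n$. Lemma \ref{degrees} gives $\delta\leq(n+2)^nm^nv$. Hence $$\delta\leq(n+2)^{5n}v,\qquad M\leq(n+2)^2(2n+4)^{2n}.$$ By Lemma \ref{components} and Theorem \ref{count}, we conclude that $$N(W)\leq4(n+2)^{7n}(2n+4)^{2n^2}v\leq(2n+4)^{2n^2+7n}v,$$ as claimed.
\end{proof}

\section{Varieties with many components} \label{examples}

We now test three features of Theorem \ref{main}: the growth in the volume, the growth in the dimension, and the smoothability assumption.

\subsection{Growth in the volume} \label{linear}

For $1\leq i\leq n$, let smooth curves of genus $g_i\geq2$ degenerate to a stable curve with $2g_i-2$ components. The product of these stable curves is the stable limit $W$ of the products. It satisfies $$N(W)=\prod_i(2g_i-2)=K_W^n/n!.$$ Thus no bound which is sublinear in the volume holds in any dimension.

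\subsection{Growth in the dimension} \label{exponential}

\begin{proposition}
Let $n=2e-1$, $q=e+1$ and $d=2q=n+3$. The stable limit $W$ of the hypersurfaces $$X=\Big\{z^d+\sum_{i=1}^e\big(tx_i^d+x_i^qy_i^q+ty_i^d\big)=0\Big\}\subset\P^{n+1}$$ has $K_W^n=n+3$ and $N(W)\geq2^e$.
\end{proposition}

\begin{proof}
The binary forms in the sum have simple roots, so $X$ is smooth. We have $K_X=\O_X(1)$, which gives the volume. Set $z=1$, $A_i=tx_i^d$, $B_i=x_i^qy_i^q$ and $C_i=ty_i^d$. Let $\Omega$ be the residue on $X$ of $$\frac{\dlog x_1\wedge\dlog y_1\wedge\cdots\wedge\dlog x_e\wedge\dlog y_e}{1+\sum_i(A_i+B_i+C_i)}.$$

Up to constants, $(2A_i+B_i)\Omega$ and $(2C_i+B_i)\Omega$ are wedge products of logarithmic differentials. By (\ref{weight}), they have weight $\geq0$ at every divisorial valuation. Since $A_iC_i=t^2B_i^2$, one of $A_i,C_i$ has larger value than $B_i$ at any given valuation. It follows that $B_i\Omega$ has weight $\geq0$. Then so do $A_i\Omega$, $C_i\Omega$, and $\Omega=-\sum_i(A_i+B_i+C_i)\Omega$.

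Put $x_i=t^{-1/d}x_i'$ and $y_i=t^{1/d}y_i'$. Let $w$ extend the Gauss valuation in all the new coordinates except $x_1'$. The equation of $X$ shows that $x_1'$ is a unit as well. The residues of the $A_i$ and $B_i$ satisfy $1+\sum_i(A_i+B_i)=0$, and they generate a field of transcendence degree $n$. So they form a generic point of that hyperplane. Hence $2A_1+B_1$ is a unit at $w$. Since $(2A_1+B_1)\Omega$ is a constant times the wedge product of the logarithmic differentials of our Gauss coordinates, we get $\wt_\Omega(w)=0$.

The form $\Omega^m\prod_iA_i^{\alpha_i}B_i^{\beta_i}$ is regular on $X$ when $$\alpha_i\geq0,\qquad\beta_i\geq m/q,\qquad\sum_i(\alpha_i+\beta_i)\leq(1-1/d)\,m.$$ In that case it has weight $\geq0$ everywhere and weight $0$ at $w$. We have $e/q=1-2/d$. So for large $m$ there is a solution which remains a solution when any one exponent is increased by $1$. The ratios of the resulting forms include all $A_i$ and $B_i$. By Lemma \ref{components}(2), the valuation $w$ defines a component of $W$. Interchanging $x_i$ and $y_i$ for any set of indices, we obtain $2^e$ components, which are distinguished by the signs of the values of the $x_i$.
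\end{proof}

\subsection{Without smoothability} \label{nonsmoothable}

Let $a_1=2,a_2=3,a_3=7,\ldots$ be Sylvester's sequence, defined by $a_{j+1}=P_j+1$ with $P_j=a_1\cdots a_j$. Then $\sum_{i\leq j}1/a_i=1-1/P_j$ and $P_j\geq2^{2^{j-1}}$. Its use for producing small volumes is well known; see \cite{ETW23}.

\begin{proposition}
For $n\geq3$ and $k\geq4$ there is a stable $n$-fold $W$ with $N(W)=k$ and $K_W^n=k/P_n^{\,n-2}$.
\end{proposition}

\begin{proof}
Write $P=P_n$. Let $S\subset\A^k$ be the union of the $k$ coordinate planes with coordinates $(y_j,y_{j+1})$, where $j\in\Z/k$. This is the cone over a cycle of lines. It is Gorenstein and semi log canonical, and its canonical sheaf is generated in degree $0$. Give weight $1$ to each $y_j$ and weight $P/a_i$ to $x_i$. Let $W$ be the weighted projectivization of $$\Big\{\sum_{i=1}^nx_i^{a_i}+\sum_{j=1}^ky_j^P=0\Big\}\subset\A^n\times S.$$ Near a point with $x\neq0$, this cone is analytically isomorphic to an open subset of $\A^{n-1}\times S$. It is smooth at its other nonzero points. The action of $\C^*$ is free outside $\{y=0\}$, which has codimension two. So $W$ is semi log canonical, and $K_W=\O_W(P-\sum_iP/a_i)=\O_W(1)$ is ample. Each of the $k$ components is a hypersurface of degree $P$ in $\P(P/a_1,\ldots,P/a_n,1,1)$, and so it has volume $P^{2-n}$.
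\end{proof}

By Theorem \ref{main}, for large $n$ none of these varieties is a stable limit of smooth varieties with ample canonical class, even when $K_W^n$ is an integer.

\begin{remark} \label{tiny}
A single component of a smoothable variety can be just as small. Let $P=P_{n+1}$, and consider the projective closure of $$\sum_{i=1}^{n+1}x_i^{a_i}+G(x)=t^P,$$ where $G$ is a general form of large degree $d$. Blow up the origin of the total space with weights $(P/a_1,\ldots,P/a_{n+1},1)$. The central fibre then has two components, which meet transversally up to finite quotients. Its canonical class is ample for $d\gg0$, so it is the stable limit. The exceptional component is the weighted hypersurface $\{\sum_ix_i^{a_i}=t^P\}$. The canonical class of the limit restricts to $\O(1)$ on it, with volume $P^{1-n}$. Therefore Theorem \ref{main} cannot be deduced from a lower bound for the volume of each component.
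\end{remark}

\end{document}
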